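\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\tp}{\widetilde{p}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
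\DeclareMathOperator{\cofib}{cofib}

\title{The optimal vanishing line for the cokernel of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonzero element of the $k$th $p$-local stable stem which vanishes $K(1)$-locally has Adams filtration at most $k/(2p^2-2)+O(\log k)$, with an error term that is bounded on average. The same holds for every finite spectrum. The slope, which is $1/6$ at the prime $2$, is the slope of the $v_2$-periodic families.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cA$ be the mod $p$ Steenrod algebra. By work of Adams \cite{Ada66a}, Anderson--Davis \cite{AD73} and Miller--Wilkerson \cite{MW81}, the cohomology of a bounded below $\cA$-module vanishes above a line whose slope is set by the first Margolis homology group that is nonzero. Heard and Krause \cite{HK18} established the motivic form of this theorem. They also used it to explain why the region above a line of slope $1/2$, studied by Guillou and Isaksen \cite{GI15}, consists of periodic classes. All of these results describe the $E_2$-page of an Adams spectral sequence.

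For the homotopy groups of the sphere, the corresponding question concerns the $E_\infty$-page. Its upper edge is occupied by the image of $J$ and, at $p=2$, by Adams's $\mu$-family. For $k\ge2$ these generate a subgroup of $\pi_kS_{(p)}$ that is complementary to the kernel of
\[
\pi_kS_{(p)}\longrightarrow \pi_kL_{K(1)}S .
\]
Apart from the $\mu$-family, this kernel is thus a copy of the cokernel of $J$. Let $\Gamma_p(k)$ be the largest Adams filtration of a nonzero element of the kernel, or $0$ if there is none. Upper bounds for $\Gamma_p$ are a main input to the classification of highly connected manifolds in \cite{BHS23}.

\begin{rem}
Slopes refer to the plane with coordinates (stem, filtration). We write $q=|v_1|=2p-2$ and $e=|v_2|=2p^2-2$, and $\ord$ denotes the $p$-adic valuation.
\end{rem}

The $v_2$-periodic families lie along lines of slope $1/e$, so no smaller slope can bound $\Gamma_p$. Two approaches have been used, and both stop short of $1/e$.
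\begin{enumerate}
\item One can work on the $E_2$-page. After $Q_0$ and $Q_1$, the next Margolis element is not $Q_2$. It is $P^1_2$ at $p=2$ and $P^0_1$ at odd primes, and these give the slopes $1/5$ and $1/(p^2-p-1)$. These are the slopes that appear in Chang's result for the mod $2$ Moore spectrum \cite{Cha20} and in Andrews's calculation for the sphere at odd primes \cite{And15}.
\item One can use the $bo$- or $BP\langle1\rangle$-resolution. Davis and Mahowald \cite{DM89} obtained $\Gamma_2(k)\le \frac{3}{10}k+O(\log k)$, and Gonz\'alez \cite{Gon00} found an odd-primary analog. Using the nilpotence theorem, Burklund \cite[App.~B]{BHS23} improved these to
\[
\Gamma_p(k)\le \frac{2p-1}{2p-2}\cdot\frac{k}{e}+o(k),
\]
which has slope $1/4$ at $p=2$.
\end{enumerate}

We show that $1/e$ is the correct slope. For $k\ge1$ put
\[
\delta(k)=\max_{n\ge1}\big(\ord(n)-|n-k|\big).
\]
Then $0\le\delta(k)\le\log_p(2k)$. For $m\ge 1$, at most $6Np^{-m}$ of the integers $k\le N$ have $\delta(k)\ge m$, so $\delta$ is bounded on average. The following is proved as Theorem~\ref{thm:main}.

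\begin{thmx}\label{thmA}
Let $p$ be any prime and let $X$ be a finite $p$-local spectrum. There is a constant $C$ such that, for all $k\ge1$, every nonzero element in the kernel of $\pi_kX\to\pi_kL_{K(1)}X$ has Adams filtration at most
\[
\frac{k}{2p^2-2}+C\big(1+\delta(k)\big).
\]
\end{thmx}

Taking $X$ to be the sphere gives the next statement; see Example~\ref{ex:sharp}, where we also discuss the lower bound at $p=2$ and $p=3$.

\begin{thmx}\label{thmB}
At every prime, $\Gamma_p(k)\le k/(2p^2-2)+O(\log k)$. In particular $\Gamma_2(k)\le k/6+O(\log k)$. For $p\ge5$ we have $\limsup_k\Gamma_p(k)/k=1/(2p^2-2)$.
\end{thmx}

We do not know how to remove the term $\delta(k)$, and the constant $C$ is not explicit; see Remark~\ref{rem:limits}.

The proofs in \cite{DM89,Gon00}, which build on \cite{Mah81,LM87}, lift a class through the stages of a resolution and give up some Adams filtration at each stage. The number of stages grows linearly with the stem, so these losses change the slope. We also lift classes, but through the Adams--Novikov tower, which we separate into a $v_1$-periodic part and a $v_1$-torsion part. In the periodic part the loss is bounded on average. In the torsion part there is a vanishing line of slope $1/e$ at every stage, and Margolis homology shows that its intercept falls \emph{at any prescribed linear rate} as the stage increases. Choosing this rate larger than the rate of loss keeps the class above the line at every stage, and so forces it to be zero.

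Several ingredients come from earlier work. The calculation in Lemma~\ref{lem:miller} is Miller's \cite{Mil81}, and at $p=2$ that of Andrews and Miller \cite{AM17}. The use of Adams operations in Lemma~\ref{lem:adams} follows Burklund \cite{Bur22}. The passage from one finite spectrum to all others follows Hopkins, Palmieri and Smith \cite{HPS99}. The idea of applying this to J.~Smith's complexes is due to Hopkins and Smith, who used it to study the Adams--Novikov $E_\infty$-page (see \cite{Mat18}).

Section~\ref{sec:background} recalls synthetic spectra and contains two formal lemmas. In Section~\ref{sec:cobar} we introduce the filtered complexes that describe the two parts of the tower. The periodic part is treated in Section~\ref{sec:periodic}. Section~\ref{sec:proof} treats the torsion part and proves the main theorem.

\section{Background}\label{sec:background}

All spectra are $p$-local. We keep track of Adams filtrations with $H\F_p$-synthetic spectra. Their deformation parameter will be called $\lambda$, to distinguish it from the motivic class $\tau$. We need the following facts from \cite[\S4]{Pst23} and \cite[\S9]{BHS23}.

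\begin{thm}[Pstr\k{a}gowski, Burklund--Hahn--Senger]\label{thm:syn}
There is a presentably symmetric monoidal stable $\infty$-category $\Syn$, with unit $\one$, and a symmetric monoidal functor $\nu\colon\Sp\to\Syn$ with the following properties.
\begin{enumerate}[(i)]
\item The functor $\nu$ preserves filtered colimits, and it preserves those cofiber sequences that are short exact on mod $p$ homology. The category $\Syn$ is generated by compact invertible objects $S^{k,s}$, with $S^{k,0}=\nu S^k$ and $\Sigma S^{k,s}=S^{k+1,s-1}$.
\item There is a map $\lambda\colon S^{0,-1}\to\one$. The $\lambda$-invertible objects form a copy of $\Sp$, and $\lambda^{-1}\nu X=X$.
\item A map $X\to Y$ of Adams filtration at least $s$ lifts to a map $\Sigma^{0,s}\nu X\to\nu Y$.
\item Let $X$ be bounded below and of finite type. Then $\pi_{k,s}(\nu X/\lambda)\cong\Ext_{\cA}^{s,k+s}(H^*X,\F_p)$. If the Adams spectral sequence of $X$ collapses at $E_2$, then $\pi_{k,s}\nu(X^\wedge_p)$ is the subgroup of $\pi_kX^\wedge_p$ of elements of filtration at least $s$.
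\end{enumerate}
\end{thm}

For $Z\in\Syn$ and $w\in\Z$, let $Z(w)$ be the spectrum of maps from $S^{0,w}$ to $Z$. This is an exact functor of $Z$. We have $\pi_kZ(w)=\pi_{k,w-k}Z$, and $\lambda$ induces maps $Z(w)\to Z(w-1)$. Let $\tp\in\pi_{0,1}\one$ be the lift of $p$ whose cofiber is $\nu(S/p)$, so that $\lambda\tp=p$.

\begin{defn}
A class of compact objects of $\Syn$ is \emph{generic} if it is closed under bigraded suspensions and extensions, and if it contains a compact object $Z$ whenever some power $\lambda^N\colon\Sigma^{0,-N}Z\to Z$, with $N\ge0$, factors through one of its members.
\end{defn}

\begin{lem}\label{lem:generic}
If a generic class contains $\nu W$ for one finite spectrum $W$ with nonzero rational homology, then it contains $\nu X$ for every finite spectrum $X$.
\end{lem}

\begin{proof}
Let $\iota\colon\Sp\to\Syn$ be the colimit-preserving functor with $\iota(S)=\one$. For finite $X$, the objects $\iota X$ and $\nu X$ are compact and agree after inverting $\lambda$. Hence a power of $\lambda$ on either one factors through a suspension of the other, and one lies in the class exactly when the other does. The finite $X$ for which $\iota X$ lies in the class form a thick subcategory. It contains $W$, so by the thick subcategory theorem \cite{HS98} it contains all finite spectra.
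\end{proof}

Let $I$ be the fiber of $\one\to\nu BP$. For $Z\in\Syn$ put $Z_\sigma=I^{\otimes\sigma}\otimes Z$ if $\sigma\ge0$, and $Z_\sigma=Z$ if $\sigma\le0$. For $\sigma<\sigma'$ put
\[
Z[\sigma,\sigma']=\cofib(Z_{\sigma'}\to Z_\sigma).
\]
These are exact functors of $Z$, and there are natural maps $Z[\sigma,\sigma']\to Z[\sigma-1,\sigma'-1]$. For fixed $t$ and $w$, the groups $\pi_{t-\sigma}Z[\sigma,\sigma+1](w)$ form a cochain complex indexed by $\sigma$. By \cite[Prop.~2.14]{MNN17} it is the normalized complex of the cosimplicial group
\[
\pi_t\big(\nu BP^{\otimes(\bullet+1)}\otimes Z\big)(w).
\]
We write $H^{\sigma,t}_w(Z)$ for its cohomology, which is zero for $\sigma<0$.

\begin{lem}\label{lem:lift}
Fix $k$, $w$ and $\sigma<\sigma'$. Let $r_j\ge0$ be integers for $\sigma\le j<\sigma'$, and put $w_j=w-\sum_{\sigma\le l<j}r_l$. If $\lambda^{r_j}$ annihilates $H^{j,k+j}_{w_j}(Z)$ for $\sigma\le j<\sigma'$, then the map
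\[
\pi_kZ[\sigma,\sigma'](w)\longrightarrow\pi_kZ[\sigma-1,\sigma'-1](w_{\sigma'})
\]
is zero.
\end{lem}

\begin{proof}
Let $y$ lie in the source. For $\sigma\le j<\sigma'$ we construct $y_j\in\pi_kZ[j,\sigma'](w_j)$ having the same image in $Z[\sigma-1,\sigma']$ as $\lambda^{w-w_j}y$. We begin with $y_\sigma=y$.

Suppose that $y_j$ is given and $j\le\sigma'-2$. Its image $c$ in $Z[j,j+1]$ is a cocycle, because it lifts to $Z[j,j+2]$. So $\lambda^{r_j}c$ is the coboundary of some $b\in\pi_{k+1}Z[j-1,j](w_{j+1})$. Let $\partial$ be the boundary map of the cofiber sequence
\[
Z[j,\sigma']\to Z[j-1,\sigma']\to Z[j-1,j].
\]
Then $\lambda^{r_j}y_j-\partial b$ vanishes in $Z[j,j+1]$, and we let $y_{j+1}$ be a lift of it. This has the required image, since $\partial b$ vanishes in $Z[j-1,\sigma']$.

The last class $y_{\sigma'-1}$ maps to zero in $Z[\sigma-1,\sigma'-1]$, which proves the lemma.
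\end{proof}

\section{Some filtered cobar complexes}\label{sec:cobar}

We call a finite spectrum \emph{even} if it has cells only in even dimensions. For such an $X$, consider the cobar complex
\[
C^\sigma(X)=\pi_*\big(BP^{\wedge(\sigma+1)}\wedge X\big).
\]
Each term is a free $BP_*$-module, and its Adams filtration $F^i$ is the filtration by powers of $(p,v_1,v_2,\ldots)$. We set $F^i=C^\sigma(X)$ for $i\le0$ and form the Rees complex $\tC(X)=\bigoplus_{i\in\Z}F^iC(X)$. Its terms are free over
\[
\tQ=\Z_{(p)}[\lambda,a_0,a_1,a_2,\ldots]/(\lambda a_0-p),
\]
where $a_n$ is $v_n\in F^1$, with $v_0=p$, and $\lambda$ is $1\in F^{-1}$. We write $H^{\sigma,t,i}$ for cohomology in internal degree $t$ and Rees degree $i$.

The quotient $\tC(X)/\lambda$ is the cobar complex of $P=\F_p[t_1,t_2,\ldots]$ with coefficients in $Q\otimes H_*X$. Here $Q=\F_p[a_0,a_1,\ldots]$ has coaction $a_n\mapsto\sum_ja_j\otimes t_{n-j}^{p^j}$; see \cite[\S4.4]{Rav86}. (At $p=2$, the cohomology of $P$ with coefficients in $Q$ is a regrading of the cohomology of the Hopf algebra called $\cA/\tau$ in \cite{HK18}.)

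The class $a_0$ is invariant, and $a_1$ is invariant modulo $a_0$. We can therefore make the following definition.

\begin{defn}
For an even finite spectrum $X$, let
\begin{align*}
N^1(X)&=\tC(X)/a_0^\infty, & M^1(X)&=a_1^{-1}N^1(X),\\
N^2(X)&=M^1(X)/N^1(X), & E(X)&=M^1(X)/\lambda^\infty.
\end{align*}
\end{defn}

The maps $N^1(X)\to M^1(X)\to\lambda^{-1}M^1(X)$ are injective, because $a_1$ and $\lambda$ are independent polynomial generators of $\tQ/a_0$.

We now realize these complexes in $\Syn$. Let $m=1$ if $p$ is odd and $m=4$ if $p=2$. Adams's self-map of $S/p$ \cite{Ada66b} induces a unit multiple of $v_1^m$ on $BP$-homology, and it can be chosen of Adams filtration $m$ (for $p=2$, see \cite{DM81}). It therefore lifts to a map $v\colon\Sigma^{qm,m}\one/\tp\to\one/\tp$. Let $V$ be the cofiber of $v$, and let $L$ be the finite localization of $\Syn$ away from the bigraded suspensions of $V$. This is a smashing localization. Put
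\begin{align*}
\bN^1&=\cofib(\one\to\one[\tp^{-1}]), & \bM^1&=L\bN^1,\\
\bN^2&=\cofib(\bN^1\to\bM^1), & \bE&=\cofib(\bM^1\to\lambda^{-1}\bM^1).
\end{align*}
Since $\lambda^{-1}V$ has type $2$, we have $\lambda^{-1}\bM^1=L_1^fS/p^\infty$. By the telescope conjecture at height one \cite{Mah81,Mil81}, this is $L_1S/p^\infty$.

\begin{lem}\label{lem:realize}
Let $X$ be an even finite spectrum. Then, compatibly with $\lambda$,
\[
H^{\sigma,t}_w(\bN^2\otimes\nu X)\cong H^{\sigma,t,w-t}(N^2(X))
\quad\text{and}\quad
H^{\sigma,t}_w(\bE\otimes\nu X)\cong H^{\sigma,t,w-t}(E(X)).
\]
\end{lem}

\begin{proof}
Let $B=BP^{\wedge(\sigma+1)}$. We first note that
\[
\pi_{*,*}(\nu B\otimes\nu X)=\tC^\sigma(X).
\]
For the $p$-completion of $B\wedge X$ this follows from Theorem~\ref{thm:syn}(iv). It passes to $B\wedge X$ itself, because the cofiber of the completion map is rational and the subgroups $F^i$ are $p$-adically open. The class $\tp$ acts as $a_0$, so $K=\nu B\otimes\nu X\otimes\bN^1$ has homotopy groups $N^1(X)^\sigma$.

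Next we show that $LK=K[a_1^{-1}]$. The homotopy of $\nu B/a_0$ lies in even stems and has no $\lambda$-torsion. A self-map of this $\nu B$-module, of even stem, is therefore determined by its effect on $1$ after inverting $\lambda$. Hence $\nu B\otimes v$ is a unit multiple of $a_1^m$, and
\[
\nu B\otimes V\simeq(\nu B/a_1^m)\otimes\one/\tp.
\]
It follows that $K[a_1^{-1}]\otimes V=0$, so $K[a_1^{-1}]$ is $L$-local. The fiber of $K\to K[a_1^{-1}]$ is built from suspensions of $\nu B\otimes V\otimes\nu X$, so it is $L$-acyclic. Thus $LK=K[a_1^{-1}]$, and its homotopy groups are $M^1(X)^\sigma$.

Each cosimplicial operator is induced by a ring map that fixes $a_1$ modulo $a_0$. Its effect on $M^1(X)$ is therefore determined by its effect on $N^1(X)$, and so agrees with the algebraic one. The lemma now follows from the long exact sequences and the injectivity noted above.
\end{proof}

\section{The $v_1$-periodic complex}\label{sec:periodic}

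In this section we bound the power of $\lambda$ needed to annihilate the cohomology of $E(X)$. Let $X_0$ be the sphere if $p$ is odd, and the cofiber of $\eta$ if $p=2$. For $n\ge1$ write $\ell(n)=1+\ord(n)$.

We begin modulo $a_0$, with the complex
\[
K=a_1^{-1}\tC(X_0)/a_0.
\]
This is the Rees complex of a filtration $F^\bullet$ on $D=v_1^{-1}C(X_0)/p$.

\begin{lem}[Miller, Andrews--Miller]\label{lem:miller}
If $i\le t/q-2$, then $\lambda$ annihilates $H^{\sigma,t,i}(K/\lambda^\infty)$ for every $\sigma$.
\end{lem}

\begin{proof}
We recall the first two pages of the spectral sequence of the filtered complex $D$, following \cite{Mil81,AM17}.

The assignment $a_{n+1}\mapsto a_1t_n^p$ identifies the comodule algebra $a_1^{-1}Q/a_0$ with $\F_p[a_1^{\pm1}]\otimes\F_p[t_1^p,t_2^p,\ldots]$. By change of rings,
\[
E_1=\F_p[a_1^{\pm1}]\otimes H^*(\overline P;H_*X_0),\qquad \overline P=P/(t_1^p,t_2^p,\ldots).
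\]
Every $t_n$ is primitive in $\overline P$. Write $h_n$ for the class of $t_n$, and $b_n$ for the class of $\sum_{0<a<p}\frac1p\binom pa t_n^a\otimes t_n^{p-a}$. For odd $p$ we get
\[
E_1=\F_p[a_1^{\pm1}]\otimes\Lambda(h_1,h_2,\ldots)\otimes\F_p[b_1,b_2,\ldots].
\]
For $p=2$ we have $b_n=h_n^2$. The $E_1$-page for the sphere is then $\F_2[a_1^{\pm1},h_1,h_2,\ldots]$, and the one for $X_0$ is its quotient by $h_1$.

To find $d_1$ we project to the Hopf algebra
\[
\Sigma(1)=\F_p[v_1^{\pm1}][t_1,t_2,\ldots]/(t_n^p-v_1^{p^n-1}t_n)
\]
of \cite[\S6.1]{Rav86}, filtered by powers of $v_1$. On $E_1$-pages this projection is the change of rings isomorphism above. Modulo filtration $2$, the identity $\sum^F\Delta(t_n)=\sum^Ft_j\otimes t_l^{p^j}$ gives
\[
\Delta(t_{n+1})\equiv t_{n+1}\otimes1+1\otimes t_{n+1}\pm v_1\sum_{0<a<p}\frac1p\binom pa t_n^a\otimes t_n^{p-a}
\]
in $\Sigma(1)$, for $n\ge1$ if $p$ is odd and for $n\ge2$ if $p=2$. So $d_1h_{n+1}=\pm a_1b_n$ for these $n$.

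Let $h=h_1$ if $p$ is odd and $h=h_2$ if $p=2$. Then $d_1h=0$ in the spectral sequence for $X_0$, for degree reasons. Since $d_1$ is a derivation, $E_1$ is a Koszul complex, and
\[
E_2=\F_p[a_1^{\pm1}]\{1,h\}.
\]
The class $h$ has filtration $0$ and internal degree at most $3q$. So in internal degree $t$, the $E_2$-page vanishes in filtrations less than $t/q-3$.

In Rees degree $i$ the complex $K/\lambda^\infty$ is $D/F^i$, and $\lambda$ is the projection to $D/F^{i-1}$. Let $x\in F^j$ be a cocycle modulo $F^i$, with $j\le i-2$. Then $x$ defines a class on the $E_2$-page in filtration $j\le t/q-4$, and this class is zero. So $x$ is cohomologous to an element of $F^{j+1}$. Repeating this step moves $x$ into $F^{i-1}$.
\end{proof}

The next lemma is a filtered version of a torsion bound from \cite[\S2]{Bur22}.

\begin{lem}\label{lem:adams}
For $t\ge1$, the group $H^{\sigma,t,i}(E(S))$ is annihilated by $p^{\ell(t)}$.
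\end{lem}

\begin{proof}
The group is zero for odd $t$, so let $t$ be even. Take $u=1+p$ if $p$ is odd and $u=5$ if $p=2$, so that $\ord(u^{t/2}-1)=\ell(t)$. Let $\psi\colon BP\to BP$ be the Adams operation that acts on $\pi_{2n}$ by $u^n$. It is a map of homotopy ring spectra. The map $\psi^{\wedge(\sigma+1)}$ acts on $C^\sigma(S)$ in internal degree $t$ by $u^{t/2}$, as can be checked rationally.

Any two ring maps induce cosimplicially homotopic maps of Amitsur complexes. For $\psi$ and the identity, the $j$th component of the homotopy is the map
\[
BP^{\wedge(\sigma+2)}\to BP^{\wedge(\sigma+1)}
\]
that applies $\psi$ to the factors numbered $0,\ldots,j$ and then multiplies the factors numbered $j$ and $j+1$. These maps induce ring homomorphisms that preserve Adams filtration. They therefore act on $\tC(S)$. There they fix $\lambda$ and $a_0$, and send $a_1$ to a unit multiple of $a_1$ modulo $a_0$. So they induce a homotopy on $E(S)$, and multiplication by $u^{t/2}$ is homotopic to the identity in internal degree $t$.
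\end{proof}

\begin{prop}\label{prop:bounded}
If $t>2$ and $i\le t/q-3$, then $H^{\sigma,t,i}(E(X_0))$ is annihilated by $\lambda^{2\epsilon}$, where $\epsilon=\ell(t)+\ell(t-2)$.
\end{prop}

\begin{proof}
There is a short exact sequence of complexes
\[
0\to K/\lambda^\infty\xrightarrow{\ a_0^{-1}\ }E(X_0)\xrightarrow{\ a_0\ }E(X_0)\to0,
\]
in which the first map lowers Rees degree by one. By Lemma~\ref{lem:miller}, a class of Rees degree at most $t/q-3$ that is killed by $a_0$ is therefore killed by $\lambda$.

Let $x\in H^{\sigma,t,i}(E(X_0))$. Applying Lemma~\ref{lem:adams} to each cell of $X_0$ gives $\lambda^\epsilon a_0^\epsilon x=p^\epsilon x=0$. We show by induction that $\lambda^{\epsilon+j}a_0^{\epsilon-j}x=0$ for $0\le j\le\epsilon$. Suppose this holds for some $j<\epsilon$. Then $\lambda^{\epsilon+j}a_0^{\epsilon-j-1}x$ has Rees degree $i-2j-1$ and is killed by $a_0$. Hence it is killed by $\lambda$, which is the claim for $j+1$. The case $j=\epsilon$ is the proposition.
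\end{proof}

We can now pass to arbitrary finite spectra.

\begin{prop}\label{prop:periodic}
For every finite spectrum $X$ there is an integer $c\ge1$ with the following property. Suppose that $\sigma<\sigma'$, that $k+\sigma>c$, and that $w-k\le k/q-c$. Then the map
\[
\pi_k(\bE\otimes\nu X)[\sigma,\sigma'](w)\longrightarrow\pi_k(\bE\otimes\nu X)[\sigma-c,\sigma'-c](w-r)
\]
is zero, where
\[
r=c\sum_{n=k+\sigma-c}^{k+\sigma'+c}\ell(n).
\]
\end{prop}

\begin{proof}
Consider the class of compact $Z\in\Syn$ for which the statement holds with $Z$ in place of $\nu X$. If a constant $c$ works for $Z$, then so does every larger one.

The class contains $\nu X_0$, with $c=4$. To see this, let $j\ge\max(\sigma,0)$ and $t=k+j$. Then $t>4$, and every $w'\le w$ satisfies $w'-t\le t/q-4$. By Lemma~\ref{lem:realize} and Proposition~\ref{prop:bounded}, we may apply Lemma~\ref{lem:lift} with $r_j=2\ell(k+j)+2\ell(k+j-2)$. The sum of these numbers is at most $r$.

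The class is also generic. A bigraded suspension changes $k$ and $w$ by constants, and a factorization of $\lambda^N$ adds $N$ to $r$. Both are absorbed by increasing $c$. For extensions, let $Z'\to Z\to Z''$ be a cofiber sequence in which $Z'$ and $Z''$ have constants $c'$ and $c''$. Take a class for $Z$. After applying the map in the statement for $c''$, it vanishes for $Z''$ and so comes from $Z'$. It is then killed by the map for $c'$, applied to the interval $[\sigma-c'',\sigma'-c'']$. Thus $c=c'+c''$ works for $Z$.

The result follows from Lemma~\ref{lem:generic}.
\end{proof}

\section{Margolis homology, $v_1$-torsion, and vanishing lines}\label{sec:proof}

We turn to $N^2(X)$, and then prove Theorem~\ref{thmA}. The input is the following combination of known results.

\begin{thm}[J.~Smith, Anderson--Davis, Miller--Wilkerson]\label{thm:smith}
For every $d$ there are a nonzero even finite spectrum $W$ and a constant $b$ such that $\Ext_P^{\sigma,t}(\F_p,H_*W)=0$ whenever $t<d\sigma-b$.
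\end{thm}

\begin{proof}[Sketch of proof]
Given a finite Hopf subalgebra $B$ of the dual of $P$, Smith's construction yields a nonzero retract $W$ of a smash power of $\C P^N$ whose cohomology is $B$-free; see \cite[\S8.3, App.~C]{Rav92}, and compare \cite{Mit85}. Briefly, for large $N$ the infinitesimal group scheme defined by $B$ acts faithfully on $U=H^*\C P^N$, so it lies in a Frobenius kernel of $GL(U)$. The corresponding Steinberg module is projective over this kernel. It is also a summand of a tensor power of $U$, cut out by an idempotent in the group algebra of the symmetric group, and this idempotent lifts to $\Z_{(p)}$.

The Margolis homology of $H^*W$ then vanishes for every $P^s_t\in B$ with $s<t$. For $B$ large enough, the vanishing theorem of \cite{AD73,MW81} gives the claim. (At $p=2$ one can also use the form given in \cite[\S4]{HK18}.)
\end{proof}

\begin{lem}\label{lem:torsion}
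With $W$, $d$ and $b$ as in Theorem~\ref{thm:smith}, we have $H^{\sigma,t,i}(N^2(W))=0$ whenever $t-ei<d\sigma-b$.
\end{lem}

\begin{proof}
Consider first $\tC(W)/(a_0,a_1)$. In internal degree $t$ and Rees degree $i$ it has a finite filtration. The quotients are the cobar complexes of $P$ with coefficients in $Q_{i'}\otimes H_*W$ for $i'\ge i$, where $Q_{i'}$ is spanned by the monomials of length $i'$ in $a_2,a_3,\ldots$. The comodule $Q_{i'}$ is built from trivial comodules in degrees at least $ei'\ge ei$. So the cohomology of $\tC(W)/(a_0,a_1)$ vanishes when $t-ei<d\sigma-b$.

The complex $N^2(W)$ is built by extensions and increasing unions from the complexes
\[
a_0^{-\alpha}a_1^{-\beta}\cdot\tC(W)/(a_0,a_1),\qquad \alpha,\beta\ge1.
\]
Multiplication by $a_0^\alpha a_1^\beta$ changes $t-ei$ by $q\beta-e(\alpha+\beta)$, which is negative. So each of these complexes has vanishing cohomology in the stated range.
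\end{proof}

\begin{prop}\label{prop:torsion}
For every finite spectrum $X$ and every $d\ge0$ there is an integer $R\ge1$ with the following property. If $\sigma<\sigma'$ and
\[
w-k\ge\frac{k-d\sigma}{e}+R,
\]
then the map
\[
\pi_k(\bN^2\otimes\nu X)[\sigma,\sigma'](w)\longrightarrow\pi_k(\bN^2\otimes\nu X)[\sigma-R,\sigma'-R](w-R)
\]
is zero.
\end{prop}

\begin{proof}
Fix $d$, and consider the class of compact $Z\in\Syn$ for which such an $R$ exists. Any larger $R$ then works as well.

Choose $W$ and $b$ by applying Theorem~\ref{thm:smith} with $d+e+1$ in place of $d$. By Lemmas~\ref{lem:realize} and~\ref{lem:torsion}, the group $H_w^{j,k+j}(\bN^2\otimes\nu W)$ vanishes when
\[
w-k>\frac{k-dj+b}{e}.
\]
If $R>b/e$, the hypothesis of the proposition implies this inequality for all $j\ge\sigma$. Lemma~\ref{lem:lift}, with every $r_j=0$, shows that the class contains $\nu W$.

The class is generic, as in the proof of Proposition~\ref{prop:periodic}. Suspensions and factorizations of $\lambda^N$ change $R$ by a constant. For a cofiber sequence $Z'\to Z\to Z''$ with constants $R'$ and $R''$, any integer $R\ge R'+(1+d/e)R''$ works for $Z$. Since $W$ has nonzero rational homology, Lemma~\ref{lem:generic} applies.
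\end{proof}

The constant $c$ of Proposition~\ref{prop:periodic} does not depend on $d$. This allows us to choose $d$ in terms of $c$.

\begin{thm}\label{thm:main}
Let $X$ be a finite spectrum. There is a constant $C$ such that, for all $k\ge1$, every nonzero element in the kernel of $\pi_kX\to\pi_kL_{K(1)}X$ has Adams filtration at most $k/e+C(1+\delta(k))$.
\end{thm}

\begin{proof}
The map is rationally injective, so its kernel is finite for each $k$. Each nonzero element has finite Adams filtration. It therefore suffices to treat large $k$.

Take $c$ from Proposition~\ref{prop:periodic}. Put $d=16ce$, and take $R$ from Proposition~\ref{prop:torsion} for this $d$. Set
\[
m=c+R,\qquad s=\lceil k/e\rceil+5c\,\delta(k)+100cm,\qquad n=k+2,\qquad w_0=k+s.
\]
Because $e>q$ and $\delta(k)=O(\log k)$, we may assume that $k$ is so large that
\begin{equation}\label{eq:large}
k>\dim X+1,\qquad n>c,\qquad w_0-n\le n/q-c.
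\end{equation}
Here $\dim X$ is the dimension of the top cell. Let $x\in\pi_kX$ have Adams filtration at least $s$ and vanish in $\pi_kL_{K(1)}X$. We will show that $x=0$.

\medskip\noindent\emph{Step 1: a lift of $x$.}
Let $\Psi=\cofib(\bN^1\to\lambda^{-1}\bM^1)\otimes\nu X$. There is a cofiber sequence
\begin{equation}\label{eq:psi}
\bN^2\otimes\nu X\longrightarrow\Psi\longrightarrow\bE\otimes\nu X,
\end{equation}
and there are boundary maps $\Psi\to\Sigma\bN^1\otimes\nu X\to\Sigma^2\nu X$.

Choose a lift $\tilde x\in\pi_k\nu X(w_0)$ of $x$. Modulo $\lambda$, the homotopy of $\nu X[\tp^{-1}]$ is the localization of $\Ext_{\cA}(H^*X,\F_p)$ at the class that detects $p$. By Adams's vanishing line, applied to each cell, this lies in stems at most $\dim X$. So $\lambda$ acts bijectively on $\pi_{k,*}\nu X[\tp^{-1}]$. Inverting $\lambda$ gives $\pi_kX[1/p]=0$, so these groups vanish. Hence $\tilde x$ lifts to a class
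\[
x'\in\pi_{k+1}(\bN^1\otimes\nu X)(w_0).
\]
The image of $x'$ in $\lambda^{-1}\bM^1\otimes\nu X$ is the image of $x$ in
\[
\pi_{k+1}(L_1X/p^\infty)\cong\pi_kL_1X.
\]
This group injects into $\pi_kL_{K(1)}X$, because $k>\dim X+1$. So the image of $x'$ is zero, and $x'$ lifts to a class $z\in\pi_n\Psi(w_0)$.

\medskip\noindent\emph{Step 2: the total loss of filtration.}
For $i\ge0$ define
\[
\sigma_i=im,\qquad r_i=c\sum_{l=n+\sigma_i-c}^{n+\sigma_i+2m+c}\ell(l),\qquad w_{i+1}=w_i-r_i-R.
\]
We claim that
\begin{equation}\label{eq:above}
w_i-r_i-n\ge\frac{n-d(\sigma_i-c)}{e}+R\qquad\text{for all }i\ge0.
\end{equation}

Each integer occurs in at most five of the sums defining $r_0,\ldots,r_i$, since these ranges have length at most $4m$ and are spaced $m$ apart. The integers that occur form an interval with at most $N=\sigma_i+4m+1$ elements, all within distance $N+1$ of $k$. The largest valuation on this interval is thus at most $\delta(k)+N+1$. Let $l_0$ be a point where it is attained. Every other $l$ in the interval satisfies $\ord(l)\le\ord(l-l_0)$, so the remaining valuations add up to at most $N$. The sum of $\ell$ over the interval is therefore at most $3N+\delta(k)+1$. Since $iR\le\sigma_i$, we obtain
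\[
w_0-(w_i-r_i)=iR+\sum_{j\le i}r_j\le16c\,\sigma_i+5c\,\delta(k)+80cm.
\]
As $d/e=16c$, the terms in $\sigma_i$ cancel in \eqref{eq:above}. It remains to check that
\[
s-2\ge n/e+5c\,\delta(k)+80cm+16c^2+R.
\]
This holds by the choice of $s$, because $n/e\le k/e+1$ and $16c^2+R+3\le20cm$.

\medskip\noindent\emph{Step 3: lifting through the tower.}
We construct classes $z_i\in\pi_n\Psi_{\sigma_i}(w_i)$ that map to $\lambda^{w_0-w_i}z$, beginning with $z_0=z$.

Given $z_i$, consider its image $y$ in $\pi_n\Psi[\sigma_i,\sigma_i+2m](w_i)$. By \eqref{eq:large} and the inequality $w_i\le w_0$, Proposition~\ref{prop:periodic} applies. It shows that $y$ vanishes in
\[
\pi_n(\bE\otimes\nu X)[\sigma_i-c,\sigma_i+2m-c](w_i-r_i).
\]
By \eqref{eq:psi}, the image of $y$ in $\pi_n\Psi[\sigma_i-c,\sigma_i+2m-c](w_i-r_i)$ comes from $\bN^2\otimes\nu X$. By \eqref{eq:above}, Proposition~\ref{prop:torsion} applies to this class. It shows that $y$ vanishes in
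\[
\pi_n\Psi[\sigma_i-m,\sigma_i+m](w_{i+1}).
\]
So the image of $z_i$ in $\pi_n\Psi_{\sigma_i-m}(w_{i+1})$ lifts to $\Psi_{\sigma_i+m}=\Psi_{\sigma_{i+1}}$. We let $z_{i+1}$ be such a lift.

\medskip
Finally, apply the map $\Psi\to\Sigma^2\nu X$ and invert $\lambda$. We find that $x$ lifts to $\pi_k(\bar I^{\wedge\sigma_i}\wedge X)$ for every $i$, where $\bar I$ is the fiber of $S\to BP$. The spectrum $\bar I$ is $0$-connected, so these groups vanish for large $i$. Hence $x=0$.
\end{proof}

\begin{rem}\label{rem:limits}
The term $\delta(k)$ enters only through Lemma~\ref{lem:adams}, in internal degrees that are highly divisible by $p$. A version of Proposition~\ref{prop:bounded} with a bounded exponent, valid for $i\le(1-\varepsilon)t/q$ and $t$ large, would remove it. We have not proved this. The bounds of \cite{DM89,Gon00} also contain logarithmic terms of this kind. The constant $C$ is not explicit, because Lemma~\ref{lem:generic} rests on the thick subcategory theorem.

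One may also ask whether the kernel of $\pi_*S\to\pi_*L_n^fS$ lies below a line of slope $1/|v_{n+1}|$ when $n\ge2$. The proof of Lemma~\ref{lem:torsion} does not depend on the height. However, we have no substitute for Lemma~\ref{lem:miller} above height one, and we leave this question open.
\end{rem}

We end with the sphere and its motivic counterpart.

\begin{exmp}\label{ex:sharp}
Theorem~\ref{thm:main}, applied to $X=S$, gives the upper bound in Theorem~\ref{thmB}. For the lower bound let $p\ge5$. L.~Smith \cite{Smi70} constructed a self-map $v_2\colon\Sigma^eV(1)\to V(1)$ and showed that the composites
\[
\beta_j\colon S^{je}\longrightarrow\Sigma^{je}V(1)\xrightarrow{\ v_2^j\ }V(1)\longrightarrow S^{q+2}
\]
are nonzero for all $j\ge1$. They vanish $K(1)$-locally, because $V(1)$ is $K(1)$-acyclic. The map $v_2$ is zero on mod $p$ homology for degree reasons, so $\beta_j$ has Adams filtration at least $j$. Hence $\Gamma_p(k)>k/e$ for $k=je-q-2$. This completes the proof of Theorem~\ref{thmB}.

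At $p=3$ and $p=2$, the part of $\beta_j$ is played by the families obtained from the $v_2^9$ self-map of \cite{BP04} and the $v_2^{32}$ self-map of \cite{BMQ23}. These maps are constructed in Adams filtration $9$ and in modified Adams filtration $32$, so the families again have slope $1/e$.
\end{exmp}

\begin{exmp}
Consider the $2$-complete motivic sphere over $\C$. Betti realization inverts $\tau$ on its homotopy groups and does not lower Adams filtration \cite{DI10}. Let $x$ be an element in stem $k\ge1$ whose motivic Adams filtration exceeds $k/6+C(1+\delta(k))$. By Theorem~\ref{thm:main}, either $x$ is annihilated by a power of $\tau$, or its realization is nonzero in $\pi_kL_{K(1)}S$. The first case does occur. The powers $\eta^k$ are nonzero, are $\tau$-torsion for $k\ge4$, and lie along the line of slope $1$ that is accounted for in \cite{GI15,HK18}.
\end{exmp}

\begin{thebibliography}{MNN17}

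\bibitem[Ada66a]{Ada66a} J.~F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. \textbf{62} (1966).

\bibitem[Ada66b]{Ada66b} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5} (1966).

\bibitem[AD73]{AD73} D.~W. Anderson and D.~M. Davis, \emph{A vanishing theorem in homological algebra}, Comment. Math. Helv. \textbf{48} (1973).

\bibitem[And15]{And15} M.~Andrews, \emph{The $v_1$-periodic part of the Adams spectral sequence at an odd prime}, Ph.D. thesis, MIT, 2015.

\bibitem[AM17]{AM17} M.~Andrews and H.~Miller, \emph{Inverting the Hopf map}, J. Topol. \textbf{10} (2017).

\bibitem[BMQ23]{BMQ23} M.~Behrens, M.~Mahowald and J.~D. Quigley, \emph{The $2$-primary Hurewicz image of tmf}, Geom. Topol. \textbf{27} (2023).

\bibitem[BP04]{BP04} M.~Behrens and S.~Pemmaraju, \emph{On the existence of the self map $v_2^9$ on the Smith--Toda complex $V(1)$ at the prime $3$}, Contemp. Math. \textbf{346} (2004).

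\bibitem[Bur22]{Bur22} R.~Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A.~Senger, arXiv:2203.00670.

\bibitem[BHS23]{BHS23} R.~Burklund, J.~Hahn and A.~Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. \textbf{231} (2023).

\bibitem[Cha20]{Cha20} K.~Chang, \emph{A $v_1$-banded vanishing line for the mod $2$ Moore spectrum}, preprint, 2020.

\bibitem[DM81]{DM81} D.~M. Davis and M.~Mahowald, \emph{$v_1$- and $v_2$-periodicity in stable homotopy theory}, Amer. J. Math. \textbf{103} (1981).

\bibitem[DM89]{DM89} D.~M. Davis and M.~Mahowald, \emph{The image of the stable $J$-homomorphism}, Topology \textbf{28} (1989).

\bibitem[DI10]{DI10} D.~Dugger and D.~C. Isaksen, \emph{The motivic Adams spectral sequence}, Geom. Topol. \textbf{14} (2010).

\bibitem[Gon00]{Gon00} J.~Gonz\'alez, \emph{A vanishing line in the $BP\langle1\rangle$-Adams spectral sequence}, Topology \textbf{39} (2000).

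\bibitem[GI15]{GI15} B.~J. Guillou and D.~C. Isaksen, \emph{The motivic Adams vanishing line of slope $\frac12$}, New York J. Math. \textbf{21} (2015).

\bibitem[HK18]{HK18} D.~Heard and A.~Krause, \emph{Vanishing lines for modules over the motivic Steenrod algebra}, New York J. Math. \textbf{24} (2018).

\bibitem[HPS99]{HPS99} M.~J. Hopkins, J.~H. Palmieri and J.~H. Smith, \emph{Vanishing lines in generalized Adams spectral sequences are generic}, Geom. Topol. \textbf{3} (1999).

\bibitem[HS98]{HS98} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory. II}, Ann. of Math. \textbf{148} (1998).

\bibitem[LM87]{LM87} W.~Lellmann and M.~Mahowald, \emph{The $bo$-Adams spectral sequence}, Trans. Amer. Math. Soc. \textbf{300} (1987).

\bibitem[Mah81]{Mah81} M.~Mahowald, \emph{$bo$-resolutions}, Pacific J. Math. \textbf{92} (1981).

\bibitem[Mat18]{Mat18} A.~Mathew, \emph{Examples of descent up to nilpotence}, Springer Proc. Math. Stat. \textbf{242} (2018).

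\bibitem[MNN17]{MNN17} A.~Mathew, N.~Naumann and J.~Noel, \emph{Nilpotence and descent in equivariant stable homotopy theory}, Adv. Math. \textbf{305} (2017).

\bibitem[Mil81]{Mil81} H.~R. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra \textbf{20} (1981).

\bibitem[MW81]{MW81} H.~Miller and C.~Wilkerson, \emph{Vanishing lines for modules over the Steenrod algebra}, J. Pure Appl. Algebra \textbf{22} (1981).

\bibitem[Mit85]{Mit85} S.~A. Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology \textbf{24} (1985).

\bibitem[Pst23]{Pst23} P.~Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. \textbf{232} (2023).

\bibitem[Rav86]{Rav86} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Rav92]{Rav92} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies \textbf{128}, Princeton University Press, 1992.

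\bibitem[Smi70]{Smi70} L.~Smith, \emph{On realizing complex bordism modules}, Amer. J. Math. \textbf{92} (1970).

\end{thebibliography}

\end{document}
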